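\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sqf}{sq}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Five cubes and two biquadrates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large integer is a sum of five positive cubes and two positive biquadrates.
Earlier work of Br\"udern requires three biquadrates.
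The result belongs to a more general theorem, which also allows two fifth powers, or a biquadrate and a seventh power.
The proof reduces the five cubes to a binary quadratic form whose discriminant can be chosen after the integer to be represented.
The large sieve shows that a suitable discriminant exists.
\end{abstract}

\maketitle

\section{Introduction}

For an integer $r\ge 0$, let $s_0(r)$ be the least $s$ such that the equation
\begin{equation*}
N = x_1^3+\dots+x_r^3+z_1^4+\dots+z_s^4
\end{equation*}
is soluble in positive integers for every sufficiently large $N$.
Waring's problem for cubes and biquadrates asks for the value of $s_0(r)$.
One expects that $s_0(r)=0$ for all $r\ge 4$.

Linnik \cite{Lin43} proved $s_0(7)=0$ by grouping six cubes into a ternary quadratic form, and Watson \cite{Wat51} simplified the proof.
For fewer cubes, the known results come from the circle method.
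Br\"udern \cite{Bru88} obtained
\begin{equation}\label{known}
s_0(5)\le 3,\qquad s_0(6)\le 2.
\end{equation}
For smaller $r$, see Kawada--Wooley \cite{KW99} and Br\"udern--Wooley \cite{BW00}; for biquadrates alone, see the recent paper of Wang--Zhao \cite{WZ26}.
We know of no improvement on \eqref{known} in the literature.

Here we show that two of Linnik's seven cubes can be replaced by biquadrates.

\begin{theorem}\label{thm:main}
Every sufficiently large integer $N$ can be written as
\begin{equation*}
N = x_1^3+x_2^3+x_3^3+x_4^3+x_5^3+z_1^4+z_2^4
\end{equation*}
with positive integers $x_1,\dots,x_5,z_1,z_2$.
In other words, $s_0(5)\le 2$.
\end{theorem}

The reciprocals of the exponents sum to $13/6$, against $7/3$ for seven cubes and $29/12$ for five cubes and three biquadrates.
Theorem~\ref{thm:general} below treats other pairs of exponents, and also gives $s_0(6)\le 1$.
Both theorems are unconditional.
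The threshold for $N$ is ineffective, and we do not obtain the expected number of representations.

\subsection*{Conventions}

The letters $p$ and $\ell$ denote primes, and $\ord_p$ is the $p$-adic valuation.
A nonzero integer is \emph{$Y$-friable} if none of its prime factors exceeds $Y$.
For $n\ge 1$, put $\sqf(n)=\prod_{p^2\mid n}p^{\ord_p(n)}$.
Dickman's function is denoted by $\rho$.
The integer $N$ is always large, and $o(1)$ refers to $N\to\infty$.
Implied constants may depend on the parameters declared to be fixed, unless we say otherwise.

\section{Framework and results}\label{sec:framework}

Fix integers $k_1,k_2\ge 3$ such that
\begin{equation}\label{exponents}
\gamma:=\frac23-\Bigl(1-\frac1{k_1}\Bigr)\Bigl(1-\frac1{k_2}\Bigr)>0,
\qquad\text{and either $k_1$ is odd or $k_1=k_2=4$.}
\end{equation}
Let $\delta=\gamma/20$, and for $\bm z=(z_1,z_2)$ let $\Phi(\bm z)=z_1^{k_1}+z_2^{k_2}$.

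If $p\nmid n$, then $\Phi(\bm z)\equiv n \bmod p$ has $p+O(p^{1/2})$ solutions, by the evaluation of Jacobi sums.
So we may fix $p_*\ge k_1k_2$ such that, for $p>p_*$, there is always a solution with $p\nmid z_1z_2$.
Hensel's lemma then gives
\begin{equation}\label{units}
\ZZ_p^\times\subseteq \Phi(\ZZ_p^2)\qquad (p>p_*).
\end{equation}
Let $W=8\prod_{p\le p_*}p$, a multiple of $240$.

\begin{definition}
Call a pair $(u,v)$ of coprime positive integers \emph{admissible} if $u\equiv v\bmod W$ and $\abs{u-v}\le (u+v)/100$.
To such a pair we attach the numbers
\begin{equation*}
U=\frac{u(3v-u)^2}{4},\qquad V=\frac{v(3u-v)^2}{4},\qquad D=\frac{(u+v)(u^2+18uv+v^2)}{40},
\end{equation*}
and the binary form $g(x,y)=Ux^2+Vy^2$.
\end{definition}

We will often use the following standard fact.
\begin{equation}\label{unimodular}
\begin{split}
&\text{If $p\nmid 2UV$, then $g$ represents every element of $\ZZ_p^\times$ over $\ZZ_p$.}\\
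&\text{If also $-uv$ is a square modulo $p$, then $g$ represents every element of $\ZZ_p$.}
\end{split}
\end{equation}

\begin{lemma}\label{lem:identity}
Let $(u,v)$ be admissible.
\begin{enumerate}
\item The numbers $U,V,D$ are pairwise coprime positive integers, prime to $W$, and $U\equiv D\bmod 8$.
\item If $p\nmid W$, then $g$ represents $10D$ over $\ZZ_p$.
\item Let $b$ be a positive multiple of $D$, and let $x,y\in\ZZ$ satisfy $g(x,y)\le Db^2$.
Then
\begin{equation}\label{block}
375b^3+12b\,g(x,y)/D
\end{equation}
is a sum of five positive cubes.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Write $u=v+Wn$.
Then $\gcd(v,W)=1$, and
\begin{equation*}
U=u(v-\tfrac12Wn)^2,\quad V=v(v+\tfrac32Wn)^2,\quad D=(v+\tfrac12Wn)(v^2+vWn+\tfrac1{20}W^2n^2).
\end{equation*}
These are integers congruent to $v^3$ modulo $W/2$.
The pairwise resultants of the forms $u$, $v$, $3v-u$, $3u-v$, $u+v$, $u^2+18uv+v^2$ have no prime factors other than $2$ and $3$.
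This gives the coprimality.

(2): If $p\mid u$, then $10D\equiv V\bmod p$.
If $p\mid 3v-u$, then $10D\equiv 64v^3\equiv 4V\bmod p$.
In either case, $Vy^2=10D$ is soluble in $\ZZ_p$.
The case $p\mid V$ is symmetric.
If $p\mid D$, then $-uv$ is a square modulo $p$, because $u^2+18uv+v^2=(u+v)^2+16uv$.
So \eqref{unimodular} covers all $p\nmid UV$.

(3): Put $E=15D-4U-4V$ and $s=(u-v)/(u+v)$.
Then
\begin{equation}\label{normalized}
(U+V,\ U-V,\ D,\ E)=(u+v)^3\Bigl(\frac14,\ \frac{s(4s^2-3)}4,\ \frac{5-4s^2}{40},\ \frac{7-12s^2}{8}\Bigr).
\end{equation}
We have $16(U^3+V^3)=4(U+V)((U+V)^2+3(U-V)^2)$.
Hence the polynomial identity
\begin{equation*}
32+24w(w-3)^2+(7-3w)^3=3(5-w)^3,
\end{equation*}
evaluated at $w=4s^2$ and multiplied by $(u+v)^9/512$, says that
\begin{equation*}
16U^3+16V^3+E^3=375D^3.
\end{equation*}
Since $(a+x)^3+(a-x)^3=2a^3+6ax^2$, the cubes of the five integers
\begin{equation*}
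2bU/D\pm x,\qquad 2bV/D\pm y,\qquad bE/D
\end{equation*}
sum to \eqref{block}.
As $\abs s\le 1/100$, it follows from \eqref{normalized} that $E>0$ and $U/D,V/D\ge 0.9$.
Thus $\abs x,\abs y\le 1.1b$, and all five integers are positive.
\end{proof}

\subsection*{Proof framework}

The pairing of cubes in Lemma~\ref{lem:identity} is Linnik's.
Two pairs give only a binary form, and a binary form represents almost no integers.
The role of the fifth cube is to make the term $375b^3$ in \eqref{block} independent of $(u,v)$.
We may therefore choose $b$ and $\bm z$ first, and only afterwards look for an admissible pair with $D\mid b$ and
\begin{equation}\label{goal}
g(x,y)=D\cdot\frac{N-375b^3-\Phi(\bm z)}{12b}.
\end{equation}

A sieve ensures that the fraction in \eqref{goal} has a bounded number of unprescribed prime factors.
These must split in $\QQ(\sqrt{-uv})$.
We arrange this by letting one prime factor $\ell$ of $u$ vary in a range of size $(\log N)^{O(1)}$.
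Character sums this short are usually handled by the Generalized Riemann Hypothesis.
However, there are $N^{\delta}$ choices for $\bm z$, so an estimate on average over the moduli is enough, and the large sieve provides one.

All the other conditions must be imposed before $\ell$ is known.
They have to hold for every $\ell$ at once, and they have to fit into a modulus of size $N^{o(1)}$.

\subsection*{Results}

Our general result is the following.

\begin{theorem}\label{thm:general}
Let $k_1,k_2\ge 3$ satisfy \eqref{exponents}.
Then every sufficiently large integer is of the form $x_1^3+\dots+x_5^3+z_1^{k_1}+z_2^{k_2}$ with positive integers $x_1,\dots,x_5,z_1,z_2$.
\end{theorem}

The pairs $(k_1,k_2)$ covered are $(4,4)$, $(5,4)$, $(7,4)$, $(5,5)$, and $(3,k)$ for every $k\ge 3$.

In \S\ref{sec:family}, we construct the family of pairs $(u,v)$.
In \S\ref{sec:class}, we remove the obstruction coming from class groups.
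In \S\S\ref{sec:local}--\ref{sec:line}, we solve the congruences required of $b$ and $\bm z$.
The large sieve enters in \S\ref{sec:sieve}, and the theorems are proved in \S\ref{sec:proof}.

\section{A family of friable pairs}\label{sec:family}

Fix an integer $A\ge 2$, and put
\begin{equation*}
Y=(\log N)^{1/2},\qquad H=Y^{4A}=(\log N)^{2A}.
\end{equation*}

\begin{proposition}\label{prop:family}
There exist positive integers $u_0,v,D_0$ with $D_0\ll 1$, a real $L\in[H^{1/2},H]$, and a set $\mathcal L$ of primes in $(L,2L]$ with $\abs{\mathcal L}\gg L/\log L$, such that the following hold for each $\ell\in\mathcal L$ and $u=u_0\ell$.
\begin{enumerate}
\item The pair $(u,v)$ is admissible, and $u+v\le H$.
\item The integer $(3v-u)(3u-v)D$ is $Y$-friable.
\item We have $\sqf(D)=D_0$.
\end{enumerate}
\end{proposition}

We quote two results on friable numbers.
The second rests on the work of Green, Tao, and Ziegler on linear forms.

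\begin{lemma}[\cite{Fri72}]\label{lem:friedlander}
Fix a number field and a real $a\ge 1$.
For large $X$, there are $\gg X$ integral ideals of norm at most $X$ whose prime ideal factors all have norm at most $X^{1/a}$.
\end{lemma}

\begin{lemma}[\cite{Lac17}]\label{lem:lachand}
Fix reals $C,a_1,\dots,a_t\ge 1$, and affine-linear forms $\psi_1,\dots,\psi_t\colon\ZZ^2\to\ZZ$ whose linear parts are pairwise linearly independent.
Let $\mathcal K\subseteq[-CH,CH]^2$ be a convex set on which every $\psi_i$ is nonnegative.
Then the number of $\bm n\in\mathcal K\cap\ZZ^2$ such that $\psi_i(\bm n)$ is $H^{1/a_i}$-friable for all $i$ is
\begin{equation*}
\operatorname{vol}(\mathcal K)\prod_{1\le i\le t}\rho(a_i)+o(H^2).
\end{equation*}
\end{lemma}

Let $\mathcal O$ be the ring of integers of $\QQ(\sqrt5)$, and write $\xi'$ for the conjugate of $\xi$.
Put $\theta=9+4\sqrt5$, so that
\begin{equation*}
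\Nm(u+v\theta)=u^2+18uv+v^2,\qquad \ZZ[\theta]=\ZZ+8\mathcal O.
\end{equation*}
We use $(u,v)$ as coordinates on $\mathcal O\otimes\RR$, through $\xi=u+v\theta$.
Let $\Lambda=1+\theta+8W\mathcal O$.
Every element of $\Lambda$ has integer coordinates $u\equiv v\equiv 1\bmod W$.
Let $\mathcal R$ be the triangle
\begin{equation*}
\abs{u-v}\le (u+v)/100,\qquad 0<u+v\le H.
\end{equation*}
For $\xi\in\mathcal O$, let $\mathfrak f(\xi)=1$ if $\Nm\xi$ is nonzero and $Y$-friable, and $\mathfrak f(\xi)=0$ otherwise.

\begin{lemma}\label{lem:norm}
We have $\sum_{\xi\in\Lambda\cap\mathcal R}\mathfrak f(\xi)\gg H^2$.
\end{lemma}

\begin{proof}
Every nonzero ideal of $\mathcal O$ has a totally positive generator $\xi$ with $\xi/\xi'\in[1,7]$.
Sort the generators prime to $W$ into finitely many cells, according to the class of $\xi$ modulo $8W$ and a short interval containing $\xi/\xi'$.
The element $1+\theta$ is totally positive and lies in the interior of the cone spanned by $\mathcal R$.
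Every residue class modulo $8W$ contains totally positive $\eta$ with $\eta/\eta'$ as close as we like to any given positive real.
So if the intervals are short enough, each cell has a fixed multiplier $\eta\in\mathcal O$ that carries it into both $\Lambda$ and the cone.
For a small constant $c>0$, we then have $\eta\xi\in\Lambda\cap\mathcal R$ whenever $\Nm\xi\le cH^2$.
Also $\mathfrak f(\eta\xi)=\mathfrak f(\xi)$, since $Y$ is large.

It remains to find $\gg H^2$ ideals prime to $W$ whose norms are $Y$-friable and at most $cH^2$.
Lemma~\ref{lem:friedlander} gives this without the coprimality.
Write each of its ideals as $\mathfrak a\mathfrak b$, where $\mathfrak a$ divides a power of $W$ and $\mathfrak b$ is prime to $W$.
A given $\mathfrak a$ occurs $O(H^2/\Nm\mathfrak a)$ times, and $\sum_{\mathfrak a}1/\Nm\mathfrak a$ converges.
So one $\mathfrak a$ occurs $\gg H^2$ times, and the corresponding ideals $\mathfrak b$ suffice.
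\end{proof}

For $\xi=u+v\theta\in\Lambda\cap\mathcal R$, let $w(\xi)=1$ if $u+v$, $3v-u$, $3u-v$ are $Y$-friable and $u$ is not $H^{1/2}$-friable.
Let $w(\xi)=0$ otherwise.
We now separate $w$ from $\mathfrak f$ by the argument of Daboussi and K\'atai \cite{Kat86}.
Its use for a quadratic form times linear forms is due to Frantzikinakis and Host \cite{FH17}.

\begin{lemma}\label{lem:katai}
We have $\sum_{\xi\in\Lambda\cap\mathcal R}\mathfrak f(\xi)w(\xi)\gg H^2$.
\end{lemma}

\begin{proof}
Let $c_1=\rho(4A)^3(1-\rho(2))>0$.
Define $F=w-c_1$ on $\Lambda\cap\mathcal R$, and $F=0$ elsewhere on $\mathcal O$.
By Lemma~\ref{lem:norm}, it suffices to show that $\sum_\xi\mathfrak f(\xi)F(\xi)=o(H^2)$.

Write the four forms $u$, $u+v$, $3v-u$, $3u-v$ as $\Tr(\eta_i\xi)$, with $\eta_i\in\QQ(\sqrt5)^\times$.
Let $\Pi$ be a finite set of prime elements of $\mathcal O$ that lie above distinct large split primes, at which all $\eta_i$ are units.
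After multiplying by units, we may assume $\abs\pi,\abs{\pi'}\ge 1$ for $\pi\in\Pi$.
The sum $\nu=\sum_{\pi\in\Pi}1/\abs{\Nm\pi}$ can be made as large as we like.
In this proof, implied constants do not depend on $\Pi$, and $H$ is large in terms of $\Pi$.

Let $\pi_1\ne\pi_2$ lie in $\Pi$.
The quotient $\eta_i\pi_1/(\eta_j\pi_2)$ has valuation $1$ at $\pi_1$ and $0$ at $\pi_1'$, so it is irrational.
Thus the eight forms $\Tr(\eta_i\pi_1\xi)$, $\Tr(\eta_j\pi_2\xi)$ are pairwise linearly independent.
The set of $\xi\in\mathcal O$ with $\pi_1\xi,\pi_2\xi\in\Lambda\cap\mathcal R$ is a union of classes modulo $8W$, intersected with a convex set.
Call its cardinality $n$.
By Lemma~\ref{lem:lachand} on each class, the sums of $w(\pi_1\xi)w(\pi_2\xi)$, $w(\pi_1\xi)$, $w(\pi_2\xi)$ over this set are $c_1^2n$, $c_1n$, $c_1n$, up to errors $o(H^2)$.
Therefore
\begin{equation}\label{orthogonal}
\sum_\xi F(\pi_1\xi)F(\pi_2\xi)=o(H^2).
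\end{equation}

The functions $F(\xi)$ and $F(\pi\xi)$ are supported in $\mathcal Q=\{\xi\in\mathcal O:\abs\xi,\abs{\xi'}\le 20H\}$.
By the Chinese remainder theorem,
\begin{equation*}
\sum_{\xi\in\mathcal Q}\bigl(\abs{\{\pi\in\Pi:\pi\mid\xi\}}-\nu\bigr)^2\ll\nu H^2.
\end{equation*}
Since $\mathfrak f(\pi\xi)=\mathfrak f(\xi)$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\nu\sum_\xi\mathfrak f(\xi)F(\xi)=\sum_{\xi\in\mathcal Q}\mathfrak f(\xi)\sum_{\pi\in\Pi}F(\pi\xi)+O(\nu^{1/2}H^2).
\end{equation*}
By \eqref{orthogonal}, we have $\sum_\xi\abs{\sum_\pi F(\pi\xi)}^2\ll\nu H^2$.
Applying Cauchy--Schwarz again, we get $\sum_\xi\mathfrak f(\xi)F(\xi)\ll\nu^{-1/2}H^2$.
This suffices, since $\nu$ is arbitrarily large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Start with the $\gg H^2$ pairs counted in Lemma~\ref{lem:katai}.
Let $d$ be square-full.
Only $O(H^2/d)$ pairs have $\sqf(u+v)=d$.
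An ideal has $O(1)$ generators in $\mathcal R$, and at most $\tau(d)$ ideals have norm $d$, where $\tau$ is the divisor function.
So only $O(\tau(d)H^2/d)$ pairs have $\sqf(u^2+18uv+v^2)=d$.
The sum of $\tau(d)/d$ over square-full $d$ converges.
Hence both square-full parts are $O(1)$ for $\gg H^2$ of our pairs.

For these pairs, $\gcd(u,v)\ll 1$, since its square divides $u^2+18uv+v^2$.
The gcd is also prime to $W$.
Dividing it out leaves $\gg H^2$ distinct pairs that satisfy (1) and (2), and for which $u$ has a prime factor $\ell>H^{1/2}$.
They have $\sqf(D)\ll1$, because $D$ is odd and $\gcd(u+v,u^2+18uv+v^2)\mid 16$.

Among these pairs, $\gg H^2/\log H$ share a value $D_0$ of $\sqf(D)$ and a dyadic interval $(L,2L]$ containing $\ell$, with $H^{1/2}\le L\le H$.
There are at most $H^2/L$ possibilities for $(u/\ell,v)$, so one of them occurs $\gg L/\log H$ times.
\end{proof}

From now on, a \emph{member} is a pair $(u_0\ell,v)$ with $\ell\in\mathcal L$.
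For each member, we write $D=D_0D_1$.
Then $D_1$ is square-free and prime to $D_0$.

\section{Class group ingredients}\label{sec:class}

An integer with enough split prime factors is represented by every form in a genus, once it is represented by one of them.
This principle goes back to Bernays; see \cite{BG06}.
We need one multiplier that works for all small discriminants.
We find it by the random method of Erd\H{o}s and R\'enyi \cite{ER65}.

\begin{proposition}\label{prop:class}
Fix $C\ge 1$.
There is a positive integer $B=N^{o(1)}$, prime to $N$ and with no prime factor $\le(\log N)^C$, that has the following property.
Let $g$ be a primitive, positive definite, integral binary form of discriminant $\Delta$, where $\abs\Delta\le(\log N)^C$.
If $g$ represents an integer $m\ge1$ over every $\ZZ_p$, then $g$ represents $B^2m$ over $\ZZ$.
\end{proposition}

\begin{proof}
Let $\sigma=1+1/Y$, and let $\mathcal P$ be the set of primes $p\nmid N$ with $(\log N)^C<p\le e^Y$.
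Then
\begin{equation}\label{mass}
\sum_{p\notin\mathcal P}p^{-\sigma}\ll\log\log Y,\qquad \sum_{p\in\mathcal P}p^{-\sigma}=(1+o(1))\log Y.
\end{equation}

Let $G_\Delta$ be the form class group of discriminant $\Delta$, and let $K=\QQ(\sqrt\Delta)$.
For $p\in\mathcal P$, let $\mathfrak c_p\in G_\Delta$ be a class representing $p$ if $p$ splits in $K$, and the principal class otherwise.
A nontrivial character $\psi$ of $G_\Delta$ comes from a nontrivial primitive Hecke character of $K$ \cite[\S7]{Cox}.
Its $L$-function is entire and has conductor at most $\abs\Delta$.
The convexity bound gives $L(\sigma,\psi)\ll_\eps\abs\Delta^\eps$.

For the quadratic character $\chi$ of $K$, Siegel's theorem gives $L(1,\chi)\gg_\eps\abs\Delta^{-\eps}$.
Also $L'(s,\chi)\ll(\log\abs\Delta)^2$ for $1\le s\le 2$.
Since $\abs\Delta\le Y^{2C}$, it follows that
\begin{equation*}
\log\zeta_K(\sigma)-\log\abs{L(\sigma,\psi)}\ge(1-o(1))\log Y,
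\end{equation*}
uniformly in $\Delta$ and $\psi$.
Expanding the Euler products and using \eqref{mass}, we obtain
\begin{equation}\label{distance}
2\sum_{p\in\mathcal P}(1-\Re\psi(\mathfrak c_p))\,p^{-\sigma}\ge(1-o(1))\log Y.
\end{equation}

Let $n=\lceil(\log Y)^2\rceil$.
Choose $p_1,\dots,p_n\in\mathcal P$ independently, with probabilities proportional to $p^{-\sigma}$.
For $\abs z=1$, we have $\abs{1+z}/2\le 1-(1-\Re z)/4$.
So by \eqref{mass} and \eqref{distance}, the expectation of $\abs{1+\psi(\mathfrak c_{p_i})}/2$ is at most $9/10$.
There are $Y^{O(1)}$ pairs $(\Delta,\psi)$.
Hence some choice of the primes satisfies
\begin{equation}\label{fourier}
\sum_{\Delta}\,\sum_{\psi\ne1}\,\prod_{1\le i\le n}\frac{\abs{1+\psi(\mathfrak c_{p_i})}}2<1.
\end{equation}
Let $B=p_1\cdots p_n\le e^{nY}=N^{o(1)}$.

By \eqref{fourier} and orthogonality, every element of $G_\Delta$ has the form $\prod_i\mathfrak c_{p_i}^{e_i}$ with $e_i\in\{0,1\}$.
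Both $\mathfrak c_p^2$ and the principal class represent $p^2$.
By composition, every square in $G_\Delta$ therefore represents $B^2$.
Now $m$ is represented by some form $g_1$ in the genus of $g$ \cite[Chapter~9, Theorem~1.3]{Cas78}.
By Gauss's duplication theorem, the classes of $g$ and $g_1$ differ by a square \cite[\S3]{Cox}.
Composing once more, we see that $g$ represents $B^2m$.
\end{proof}

\section{Conditions at the small primes}\label{sec:local}

For $b\ne0$, let
\begin{equation*}
R(b,\bm z)=N-375b^3-\Phi(\bm z),\qquad T(b,\bm z)=\frac{D_0R(b,\bm z)}{12b}.
\end{equation*}
Equation \eqref{goal} then reads $g(x,y)=D_1T(b,\bm z)$.
The function $T$ is the same for all members.

\begin{lemma}\label{lem:local}
For every prime $p$, there is a point $(b_p,\bm z_p)\in\ZZ_p^3$, with $\ord_p(b_p)\le k_1+D_0$, such that $T_p=T(b_p,\bm z_p)$ is a unit and the following hold for every member.
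\begin{enumerate}
\item We have $\ord_p(D)\le\ord_p(b_p)$.
\item The form $g$ represents $D_1T_p$ over $\ZZ_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:identity}(1) throughout.

\emph{Case~1: $p=2$.}
Choose $\bm z_p\in\{0,1\}^2$ with $N-\Phi(\bm z_p)$ odd.
By Hensel's lemma, $375b_p^3+12b_p=N-\Phi(\bm z_p)$ for some unit $b_p$.
Then $T_p=D_0$, so $D_1T_p=D$.
Since $D\equiv U\bmod 8$, the equation $Ux^2=D$ is soluble in $\ZZ_2$.

\emph{Case~2: $p=3$.}
Choose $\bm z_p\in\{0,1\}^2$ with $N-\Phi(\bm z_p)=3n$ for an integer $n$.
Then $T_p=D_0(n-125b_p^3)/(4b_p)$ is a unit for some $b_p\in\{1,-1\}$, and \eqref{unimodular} applies.

\emph{Case~3: $p\ge5$ and $p\mid WD_0$.}
Here $p\nmid UVD_1$ for every member.
Let $b_p=D_0$, and choose $\bm z_p\in\{0,1\}^2$ with $p\nmid R(b_p,\bm z_p)$.
Then $T_p$ is a unit, and \eqref{unimodular} applies.

\emph{Case~4: $p\nmid WD_0$.}
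Here $\ord_p(D)\le1$.
We choose $\bm z_p$ so that $n=N-\Phi(\bm z_p)$ satisfies $1\le\ord_p(n)\le k_1$.
If $p\nmid N$, then \eqref{units} lets us take $n=p$.
If $p\mid N$, then one of $\bm z_p=(0,0)$ and $\bm z_p=(p,0)$ works.
By Hensel's lemma, there is $b_p\in p\ZZ_p$ with $375b_p^3+120b_p=n$.
Then $\ord_p(b_p)=\ord_p(n)$ and $T_p=10D_0$.
So $D_1T_p=10D$, and Lemma~\ref{lem:identity}(2) applies.
\end{proof}

Let $e=k_1+D_0+5$.
Both $b_p$ and $R(b_p,\bm z_p)$ have valuation at most $e-3$.
Therefore
\begin{equation}\label{stable}
(b,\bm z)\equiv(b_p,\bm z_p)\bmod p^e
\quad\Longrightarrow\quad
T(b,\bm z)/T_p\in1+p^3\ZZ_p\subseteq(\ZZ_p^\times)^2.
\end{equation}

\section{Conditions at a large prime power}\label{sec:line}

Since $b\asymp N^{1/3}$, we must prescribe $\Phi(\bm z)$ to a modulus about as large as $N^{1/3}$.
We take most of this modulus to be a prime power, and let the two variables deal with successive blocks of digits.
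For odd $k_1$, this is the device in the method of Golubeva and Wooley \cite{Woo13}.
For two biquadrates, we first change coordinates.

\begin{proposition}\label{prop:line}
Let $1\le q_1\le N$ be an integer.
There exist a prime $p_0\nmid q_1N$ with $p_*<p_0\le(\log N)^2$, and a positive integer $h\le(\log N)^{25}$, with the following property.

Let $P\in[N^{1/3-\delta},N^{1/3}]$ be a power of $p_0$, and let $q\le N^\delta$ be a positive integer prime to $p_0$.
Let $M\equiv N\bmod p_0$ and $\bm a\in\ZZ^2$.
Then there is a pair $\bm z(j)\in\ZZ[j]^2$ such that:
\begin{enumerate}
\item For all $j\in\ZZ$, we have $\bm z(j)\equiv\bm a\bmod q$ and $\Phi(\bm z(j))\equiv M\bmod P$.
\item For $1\le j\le N^\delta$ and $i=1,2$, we have $0<z_i(j)^{k_i}\le N^{1-\delta}$.
\item The polynomial $\Phi(\bm z(j))$ has degree $k_2$, and every prime factor of its leading coefficient divides $p_0qh$.
\end{enumerate}
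\end{proposition}

\begin{proof}
The primes up to $(\log N)^2$ in a fixed reduced residue class have product exceeding $N^3$.
So we can choose $p_0$ as stated, with $p_0\equiv2\bmod k_1$ if $k_1$ is odd.

\emph{Case~1: $k_1$ is odd.}
Let $h=1$.
Let $t$ be the largest power of $p_0$ with $t^{k_2}\le N^{1/k_1-3\delta}$.
Then $t>1$, since $\gamma<1/k_1$, and $P'=P/t^{k_2}$ is an integer.
Every $p_0$-adic unit is a $k_1$th power.
So there is an integer $z_1\in[1,p_0qt^{k_2}]$ with
\begin{equation*}
z_1\equiv a_1\bmod q,\qquad z_1^{k_1}\equiv M-t^{k_2}\bmod p_0t^{k_2}.
\end{equation*}
The integer $(M-z_1^{k_1})/t^{k_2}$ is $1$ modulo $p_0$, so it equals $\omega^{k_2}$ for some $\omega\in\ZZ_{p_0}$.
Choose an integer $w_0\in[0,qP')$ with $w_0\equiv\omega\bmod P'$ and $tw_0\equiv a_2\bmod q$.
Put
\begin{equation*}
\bm z(j)=\bigl(z_1,\ t(w_0+qP'j)\bigr).
\end{equation*}
Then (1) and (3) hold.
For (2), we have $z_1\le N^{1/k_1-\delta}$, and
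\begin{equation*}
0<z_2(j)\le2N^{1/3+2\delta}t^{1-k_2}\le N^{1/3-(1-1/k_2)/k_1+6\delta}=N^{1/k_2-\gamma+6\delta}\le N^{1/k_2-\delta}.
\end{equation*}

\emph{Case~2: $k_1=k_2=4$.}
Here $\delta=1/192$.
Choose integers $c,d\in[1,p_0)$ such that $\Gamma=c^4+d^4$ is congruent to $N$ modulo $p_0$.
Let $h=c^{12}+d^{12}$.
Introduce the coordinates $\lambda=c^3z_1+d^3z_2$ and $\mu=dz_1-cz_2$, so that
\begin{equation}\label{inverse}
z_1=(c\lambda+d^3\mu)/\Gamma,\qquad z_2=(d\lambda-c^3\mu)/\Gamma.
\end{equation}
The vector $\bm z$ is integral and congruent to $\bm a$ modulo $q$, provided that
\begin{equation}\label{classes}
\lambda\equiv c^3a_1+d^3a_2,\qquad \mu\equiv da_1-ca_2\pmod{\Gamma q}.
\end{equation}
In these coordinates, $\Phi$ has no term $\lambda^3\mu$.
It takes the shape
\begin{equation*}
\Psi(\lambda,\mu)=\Gamma^{-3}(\lambda^4+6c^2d^2\lambda^2\mu^2)+\mu^3\Psi_1(\lambda,\mu),\qquad\Psi_1\in\ZZ_{p_0}[\lambda,\mu].
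\end{equation*}

Let $t$ be the least power of $p_0$ with $t^3\ge P$.
We have $\Psi(\Gamma,t)\equiv\Gamma\equiv M\bmod p_0$.
So Hensel's lemma gives a unit $\lambda^*\in\ZZ_{p_0}$ with $\Psi(\lambda^*,t)=M$.
Choose an integer $\lambda\in[0,\Gamma qp_0t^2)$ that satisfies \eqref{classes} and $\lambda\equiv\lambda^*\bmod p_0t^2$.
Then $t^{-2}(\Psi(\lambda,tw)-M)$ lies in $\ZZ_{p_0}[w]$, and
\begin{equation*}
t^{-2}(\Psi(\lambda,tw)-M)\equiv6\Gamma^{-3}c^2d^2\lambda^2(w^2-1)\bmod p_0.
\end{equation*}
This polynomial therefore has a root $\omega\in\ZZ_{p_0}$.
Choose an integer $w_0\in[0,\Gamma qt)$ such that $w_0\equiv\omega\bmod t$ and $\mu=tw_0$ satisfies \eqref{classes}.
Define $\bm z(j)$ by \eqref{inverse}, with
\begin{equation*}
\mu=t(w_0+\Gamma qtj).
\end{equation*}
Then $\Phi(\bm z(j))\equiv M\bmod t^3$, which gives (1).
The leading coefficient in (3) is $h(qt^2)^4$.
Finally, $p_0\nmid z_i(j)$, and for $1\le j\le N^\delta$ we have
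\begin{equation*}
\abs{z_i(j)}\le p_0^{O(1)}qt^2N^\delta\le N^{2/9+3\delta}\le N^{1/4-\delta}.\qedhere
\end{equation*}
\end{proof}

\section{Contribution from biased characters}\label{sec:sieve}

Fix $\eta>0$.
Call an odd square-free integer $d$, with $1<d\le N$, \emph{biased} if
\begin{equation*}
\Bigl\lvert\sum_{\ell\in\mathcal L}\Bigl(\frac\ell d\Bigr)\Bigr\rvert>\eta\abs{\mathcal L}.
\end{equation*}
The next proof follows Linnik's treatment of the least quadratic non-residue \cite{Lin42}.
It uses only the size of the set of primes $\mathcal L$, which is all that \S\ref{sec:family} tells us about its distribution.

\begin{lemma}\label{lem:biased}
At most $N^{5/A}$ integers are biased.
\end{lemma}

\begin{proof}
Let $n=\lceil2\log N/\log L\rceil$.
Then $N^2\le L^n\le N^2L$ and $n\le\log N\le L^{1/A}$.
For a Dirichlet character $\chi$, write
\begin{equation*}
\Bigl(\sum_{\ell\in\mathcal L}\chi(\ell)\Bigr)^n=\sum_{m\le(2L)^n}c_m\chi(m),
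\end{equation*}
where $c_m$ counts the $n$-tuples from $\mathcal L$ with product $m$.
We have $c_m\le n!$ and $\sum_mc_m=\abs{\mathcal L}^n$.
For odd square-free $d$, the Jacobi symbol $(\frac\cdot d)$ is primitive modulo $d$.
So the multiplicative large sieve \cite[Theorem~7.13]{IK04} gives
\begin{equation*}
\sum_{d\text{ biased}}(\eta\abs{\mathcal L})^{2n}\le(N^2+(2L)^n)\sum_mc_m^2\le2(2Ln\abs{\mathcal L})^n.
\end{equation*}
Since $\abs{\mathcal L}\gg L/\log L$, we have $2Ln/(\eta^2\abs{\mathcal L})\le L^{2/A}$.
The number of biased integers is thus at most $2L^{2n/A}\le2(N^2L)^{2/A}\le N^{5/A}$.
\end{proof}

We combine this with a small sieve.
Let $Z=N^\delta$.

\begin{proposition}\label{prop:split}
Suppose $A$ is large enough in terms of $k_1,k_2$.
Let $Q$ be an integer divisible by every prime $\le2k_2$.
Let $f\in\ZZ[1/Q][j]$ have degree $k_2$, with leading coefficient a unit of $\ZZ[1/Q]$.
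Suppose that for $1\le j\le Z$, the value $f(j)$ is an integer in $[1,N]$ prime to $Q$.
Then there exist $j\in[1,Z]\cap\ZZ$ and $\ell\in\mathcal L$ such that
\begin{equation}\label{split}
\Bigl(\frac{-u_0\ell v}p\Bigr)=1\qquad\text{for every prime $p\mid f(j)$}.
\end{equation}
\end{proposition}

\begin{proof}
For $p\nmid Q$, the polynomial $f$ has at most $k_2<p/2$ roots modulo $p$.
We sieve by these primes in dimension $k_2$.
By the fundamental lemma \cite[Theorem~2.5]{HR74}, there is a constant $\kappa\in(0,1)$, depending only on $k_2$, such that $f(j)$ has no prime factor $\le Z^\kappa$ for $\gg Z/(\log Z)^{k_2}$ integers $j\in[1,Z]$.
Each such $f(j)$ has at most $r=1/(\delta\kappa)$ prime factors.
We require $A\ge10r$, and take $\eta=2^{-r-1}$.

Suppose a biased integer $d$ divides one of these values.
Then $d$ has a prime factor $p>Z^\kappa$ with $p\nmid Q$, so $d$ divides at most $2k_2Z^{1-\kappa}$ of the values.
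By Lemma~\ref{lem:biased}, there are at most $N^{5/A}\le Z^{\kappa/2}$ biased integers.
So we can choose $j$ such that $f(j)$ has no prime factor $\le Z^\kappa$ and no biased divisor.
For this $j$,
\begin{equation*}
\sum_{\ell\in\mathcal L}\,\prod_{p\mid f(j)}\Bigl(1+\Bigl(\frac{-u_0\ell v}p\Bigr)\Bigr)\ge(1-2^r\eta)\abs{\mathcal L}>0.
\end{equation*}
None of the symbols vanishes, because $Z^\kappa>H$.
Hence \eqref{split} holds for some $\ell$.
\end{proof}

\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $A$ as in Proposition~\ref{prop:split}, and take the family of members from Proposition~\ref{prop:family}.

\emph{Step~1: the auxiliary primes.}
Apply Proposition~\ref{prop:line} with $q_1=u_0v\prod_{p\le Y}p$, to obtain $p_0$ and $h$.
Let $\mathcal S$ be the set of primes $p\ne p_0$ dividing $q_1h$.
It contains every prime factor of $q_1$.
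With $e$ as in \eqref{stable}, let
\begin{equation*}
q_0=\prod_{p\in\mathcal S}p^e=N^{o(1)},\qquad b_1=\prod_{p\in\mathcal S}p^{\ord_p(b_p)}.
\end{equation*}
Take $B$ from Proposition~\ref{prop:class}, with $C=25A$.
Then $B$ is prime to $p_0q_0N$.
For every member, $g$ is primitive and $4UV\le H^6\le(\log N)^C$.

\emph{Step~2: the choice of $b$.}
Let $P_0$ be the largest power of $p_0$ not exceeding $N^{1/3-\delta/4}$.
We choose $b=P_0Bb_1b'$, with $b'$ prime to $p_0q_0N$, so that
\begin{equation}\label{choose-b}
376b^3\le N\le387b^3,\qquad b\equiv b_p\bmod p^e\quad(p\in\mathcal S).
\end{equation}
These conditions hold if $b'$ lies in a certain reduced class modulo $q_0$, and in a certain interval whose length and endpoints are $N^{\delta/4+o(1)}$.
The integer $p_0N$ has $N^{o(1)}$ divisors.
So by inclusion--exclusion, some such $b'$ is prime to $p_0N$.

For every member, the prime factors of $D$ lie in $\mathcal S$.
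Thus $D\mid b$, by Lemma~\ref{lem:local}(1).

\emph{Step~3: the choice of $\bm z(j)$.}
Let
\begin{equation*}
M=N-375b^3-12bB^2,\qquad q=q_0(B^2b')^2\le N^\delta,\qquad P=p_0P_0.
\end{equation*}
If $p\mid p_0Bb'$, then $p>p_*$ and $M\equiv N\not\equiv0\bmod p$.
By \eqref{units} and the Chinese remainder theorem, there is $\bm a\in\ZZ^2$ with
\begin{equation*}
\bm a\equiv\bm z_p\bmod p^e\quad(p\in\mathcal S),\qquad\Phi(\bm a)\equiv M\bmod(B^2b')^2.
\end{equation*}
Let $\bm z(j)$ be given by Proposition~\ref{prop:line}, and put
\begin{equation*}
f(j)=\frac{T(b,\bm z(j))}{B^2}=\frac{D_0R(b,\bm z(j))}{12bB^2}.
\end{equation*}

We check the hypotheses of Proposition~\ref{prop:split}, with $Q=p_0q$.
Every prime factor of $12bBD_0h$ divides $Q$.
So the conditions on the coefficients of $f$ follow from Proposition~\ref{prop:line}(3).
If $p\in\mathcal S$, then by \eqref{stable},
\begin{equation}\label{square-class}
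f(j)\in T_p\cdot(\ZZ_p^\times)^2.
\end{equation}
If $p\mid p_0Bb'$, then $R(b,\bm z(j))-12bB^2=M-\Phi(\bm z(j))$ has greater $p$-adic valuation than $12bB^2$, so $f(j)\equiv D_0\not\equiv0\bmod p$.
Thus $f(j)$ is an integer prime to $Q$.
For $1\le j\le Z$, Proposition~\ref{prop:line}(2) and \eqref{choose-b} give
\begin{equation}\label{size}
0<R(b,\bm z(j))\le12b^3.
\end{equation}
In particular, $1\le f(j)\le D_0b^2\le N$.

\emph{Step~4: the choice of the member.}
Take $j$ and $\ell$ from Proposition~\ref{prop:split}.
Let $U,V,D,g$ belong to the member $(u_0\ell,v)$, and put $m=D_1f(j)$.
We claim that $g$ represents $m$ over every $\ZZ_p$.

For $p\in\mathcal S$, this follows from Lemma~\ref{lem:local}(2) and \eqref{square-class}.
If $p\notin\mathcal S$ and $p\ne\ell$, then $p\nmid2UVD$, by Proposition~\ref{prop:family}(2).
In that case the claim follows from \eqref{unimodular}, together with \eqref{split} if $p\mid f(j)$.

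It remains to treat $p=\ell$, when $\ell\notin\mathcal S$.
Then $\ord_\ell(U)=1$ and $\ell\nmid VD$.
Also $\ell\nmid f(j)$, by \eqref{split}.
The conic $Ux^2+Vy^2=m$ has points over $\RR$ and over $\QQ_p$ for all $p\ne\ell$.
By Hilbert reciprocity,
\begin{equation*}
1=(Um,Vm)_\ell=\Bigl(\frac{Vm}\ell\Bigr).
\end{equation*}
So $Vy^2=m$ is soluble in $\ZZ_\ell$, which proves the claim.

By Proposition~\ref{prop:class}, there are now integers $x,y$ with
\begin{equation*}
g(x,y)=B^2m=\frac{D\,R(b,\bm z(j))}{12b}.
\end{equation*}
By \eqref{size}, this is at most $Db^2$.
Lemma~\ref{lem:identity}(3) therefore shows that
\begin{equation*}
375b^3+R(b,\bm z(j))=N-z_1(j)^{k_1}-z_2(j)^{k_2}
\end{equation*}
is a sum of five positive cubes.
Each $z_i(j)^{k_i}$ is positive, so it is the $k_i$th power of the positive integer $\abs{z_i(j)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k_1=k_2=4$ in Theorem~\ref{thm:general}.
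Condition \eqref{exponents} holds with $\gamma=5/48$.
\end{proof}

\end{document}
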